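\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gH}{\mathfrak H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbb H}
\newcommand{\bG}{\mathbb G}
\newcommand{\Egp}{\cE_{\rm GP}}
\newcommand{\egp}{e_{\rm GP}}
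\newcommand{\Mgp}{\mathcal M_{\rm GP}}
\newcommand{\Vext}{V_{\rm ext}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\ps}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Three-body interactions: the energy up to a bounded error]{The energy of a trapped dilute Bose gas with three-body interactions up to a bounded error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^3$, in a trap and a magnetic field, with a repulsive three-body potential in the Gross--Pitaevskii scaling. We determine the ground state energy up to an error that is bounded in $N$, with no assumption on the minimizers of the quintic Gross--Pitaevskii functional. The term of order $\sqrt N$ comes from a four-body scattering problem and is always negative. It selects the minimizers of largest $L^8$ norm as the only possible condensates. If the minimizer is unique and non-degenerate, as it always is without magnetic field, we also prove Bose--Einstein condensation with the optimal rate and derive the Bogoliubov excitation spectrum.
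\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mathematical theory of dilute Bose gases has been developed mostly for pair interactions. In the Gross--Pitaevskii regime, the leading order of the energy and Bose--Einstein condensation are known for general traps and magnetic fields~\cite{LS}. The next order and the excitation spectrum predicted by Bogoliubov were derived on the torus in~\cite{BBCS}, and in traps without magnetic field in~\cite{BSS,NT}.

For three-body interactions, the leading order theory in a trap with magnetic field is due to Nam, Ricaud, and Triay~\cite{NRT1}. See~\cite{NRT2,JV,Vis} for the thermodynamic limit and~\cite{TV} for the dynamics. In~\cite{NRT3} it was predicted that the next term in the energy of the trapped gas has order $\sqrt N$, and the question of the excitation spectrum was raised. The closest work to ours is that of Brooks~\cite{Bro}, who treated smooth potentials on the torus. He computed the term of order $\sqrt N$ with an error $O(N^{1/4})$, showed that it is negative for weak potentials, and bounded the number of excited particles by $O(\sqrt N)$.

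Here we obtain the energy with an error $O(1)$ under exactly the hypotheses of~\cite{NRT1}. In particular the condensate may have vortices, and the set of minimizers may be degenerate in an arbitrary way.

\subsection{Model}
Let $\gH=L^2(\R^3)$. On the symmetric tensor product $\gH^N$ we consider
\[
H_N=\sum_{i=1}^Nh_i+\sum_{1\le i<j<k\le N}NV\big(N^{1/2}(x_i-x_j,x_i-x_k)\big),\qquad h=(-i\nabla+A)^2+\Vext .
\]
The following assumptions hold throughout.
\begin{itemize}
\item $\Vext\in L^\infty_{\rm loc}$, and $\Vext(x)\ge c|x|^\alpha+1$ for some $c,\alpha>0$.
\item $A\in L^3_{\rm loc}(\R^3,\R^3)$, and $|A(x)|^2e^{-C|x|}\to0$ at infinity for some $C>0$.
\item $0\le V\in L^\infty(\R^6)$ is nonzero and compactly supported, and $V_{123}=V(x_1-x_2,x_1-x_3)$ is symmetric in $x_1,x_2,x_3$.
\end{itemize}
We denote by $E_N=E_N^{(1)}\le E_N^{(2)}\le\dots$ the eigenvalues of $H_N$, with multiplicity.

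Let $X_t$ be the Brownian motion in $\R^{3n}$ with generator $\Delta$. The zero-energy scattering solution for $n$ particles is
\begin{equation}\label{eq:fn}
f^{(n)}(X)=\mathbb E_X\exp\Big(-\int_0^\infty\sum_{1\le i<j<k\le n}V_{ijk}(X_t)\dd t\Big).
\end{equation}
Put $f=f^{(3)}$, $\omega=1-f$ and $F=f^{(4)}$. For a translation invariant function of $k$ points, let $\int'$ be its integral over $x_2,\dots,x_k$. We need the two constants
\begin{equation}\label{eq:kappa}
b=\int'V_{123}f_{123},\qquad \kappa=\frac12\int'V_{123}\,F\,\omega_{124}.
\end{equation}
The first is the scattering energy $b_{\mathcal M}(V)$ of~\cite{NRT1}. Both are finite and strictly positive, by Lemma~\ref{lem:scat}. Let $\egp$ be the minimum over $\|u\|_2=1$ of
\[
\Egp(u)=\ps{u,hu}+\frac b6\int|u|^6,
\]
and let $\Mgp$ be the set of minimizers. We will use the following result, in which $\gamma^{(k)}_\Psi$ is the $k$-body density matrix with trace one.

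\begin{theoremA}[{\cite[Theorems 1 and 2]{NRT1}}]
We have $E_N/N\to\egp$. If $\|\Psi_N\|=1$ and $\ps{\Psi_N,H_N\Psi_N}=N\egp+o(N)$, then there are a subsequence and a probability measure $\mathsf P$ on $\Mgp$ such that, in trace norm,
\begin{equation}\label{eq:deF}
\gamma^{(k)}_{\Psi_N}\to\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\dd\mathsf P(u),\qquad k=1,2,\dots
\end{equation}
\end{theoremA}

\subsection{Main results}
Define the corrected functional and its minimum by
\[
\cE_N(u)=\ps{u,hu}+\frac b6\int\frac{|u|^6}{1+6\kappa b^{-1}N^{-1/2}|u|^2},\qquad e_N=\min_{\|u\|_2=1}\cE_N(u).
\]
For bounded $u$ it equals $\Egp(u)-\kappa N^{-1/2}\|u\|_8^8+O(N^{-1})$. The denominator only serves to keep it bounded from below.

\begin{theorem}[Ground state energy]\label{thm:energy}
There is a constant $C$ such that
\begin{equation}\label{eq:main}
|E_N-Ne_N|\le C\qquad\text{for all }N\ge3.
\end{equation}
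Consequently,
\begin{equation}\label{eq:two}
E_N=N\egp-\kappa\sqrt N\max_{u\in\Mgp}\int|u|^8+o(\sqrt N).
\end{equation}
The remainder in~\eqref{eq:two} is $O(1)$ if, for some $c>0$ and all normalized $u$,
\begin{equation}\label{eq:growth}
\Egp(u)\ge\egp+c\dist_{L^2}(u,\Mgp)^2 .
\end{equation}
\end{theorem}

\begin{theorem}[Selection of the condensate]\label{thm:select}
If $\|\Psi_N\|=1$ and $\ps{\Psi_N,H_N\Psi_N}=E_N+o(\sqrt N)$, then every measure $\mathsf P$ in~\eqref{eq:deF} is supported on the elements of $\Mgp$ that maximize $\int|u|^8$.
\end{theorem}

For $u_0\in\Mgp$ put $q_0=1-|u_0\rangle\langle u_0|$, $\cN^\perp=\sum_i(q_0)_i$ and $\mu=\ps{u_0,hu_0}+\frac b2\|u_0\|_6^6$. The Hessian of $\Egp$ at $u_0$ is given by the real-linear operator
\[
Lg=q_0\Big[\big(h-\mu+\tfrac32b|u_0|^4\big)g+b|u_0|^2u_0^2\,\overline g\Big],\qquad g\perp u_0 .
\]
We call $u_0$ \emph{non-degenerate} if $\Re\ps{g,Lg}>0$ for all $g\ne0$. In that case $L^{-1}i$ is compact, injective and antisymmetric for the real scalar product $\Re\ps{\cdot,L\,\cdot}$. It therefore has an orthogonal basis made of pairs $g_n,g_n'\in D(h)$ with
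\begin{equation}\label{eq:BdG}
Lg_n=i\beta_ng_n',\qquad Lg_n'=-i\beta_ng_n,\qquad 0<\beta_1\le\beta_2\le\dots\to\infty .
\end{equation}
The $\beta_n$ are the Bogoliubov excitation energies.

\begin{theorem}[Optimal condensation and excitation spectrum]\label{thm:spec}
Assume that the minimizer $u_0$ is unique up to a phase and non-degenerate.
\begin{enumerate}
\item[(i)] There are $c,C>0$ such that $H_N\ge E_N+c\,\cN^\perp-C$. For large $N$, every normalized ground state $\Psi_N$ satisfies
\[
\frac cN\le1-\ps{u_0,\gamma^{(1)}_{\Psi_N}u_0}\le\frac CN .
\]
\item[(ii)] For every $j$, the difference $E_N^{(j)}-E_N$ converges to the $j$-th smallest of the finite sums $\sum_nm_n\beta_n$, $m_n\in\{0,1,2,\dots\}$, counted with multiplicity.
\end{enumerate}
\end{theorem}

\begin{remark}[No magnetic field]
If $A=0$, the minimizer $u_0>0$ is unique up to a phase, and it is the ground state of $D=h+\frac b2u_0^4-\mu$. Since $\Re\ps{g,Lg}=\ps{g,Dg}+2b\int u_0^4(\Re g)^2$, it is non-degenerate, and~\eqref{eq:growth} holds (see Section~\ref{sec:onebody}). Thus, for every trap,
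\[
E_N=N\egp-\kappa\sqrt N\int u_0^8+O(1),
\]
and the $\beta_n^2$ are the positive eigenvalues of $D^{1/2}(D+2bu_0^4)D^{1/2}$. This answers the two questions of~\cite{NRT3} mentioned above.
\end{remark}

\begin{remark}[Scope]
By Theorem~\ref{thm:spec}, the error in~\eqref{eq:main} is of the size of the spectral gap. We do not identify the term of order one in $E_N$. As in~\cite{NRT1}, hard-core potentials are not covered.
\end{remark}

\subsection{Ingredients of the proof}
\emph{Completing the square.} After displacing the field by a condensate $u$, we write the Hamiltonian as $N\cE_N(u)$, plus a linear term, plus two squares, minus a remainder. Squares in the interaction were used for pair potentials in~\cite{FS}, and Brooks~\cite{Bro} used squares of modified annihilation operators, with correlations of two, three and four particles. We first choose the square in the interaction and then solve exactly for the kinetic one. All kernels are then resolvents applied to explicit sources, so they can be estimated by the diamagnetic inequality. The remainder costs only a constant times the number of excitations (Corollary~\ref{cor:key}).

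\emph{Lower bound.} For high modes this cost is paid by the kinetic energy. The remaining modes are replaced by complex numbers, as in~\cite{LSY,LS}. Their number is independent of $N$, so the substitution costs $O(1)$. The condensate $u$ is adapted to these complex numbers, and this is why no non-degeneracy is needed.

\emph{Upper bound.} The exponential of the correlation kernels makes both squares bounded. Non-unitary exponentials of this type were used in~\cite{BCS}.

\emph{Spectrum.} Low-energy states converge once their triple correlations are removed. We derive Bogoliubov's equation of motion for the limits and conclude by irreducibility of the Fock representation.

\medskip
\noindent\textbf{Organization of the paper.}
Sections~\ref{sec:scat} and~\ref{sec:kernels} contain the few-body estimates, and Section~\ref{sec:square} the main identity. Theorem~\ref{thm:energy} is proved in Sections~\ref{sec:lower} and~\ref{sec:upper}, and the other two theorems in Sections~\ref{sec:states} and~\ref{sec:spec}.

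\medskip
\noindent\textbf{Notation.}
We put $\eps=N^{-1/2}$ and take $N$ large. We write $V_N=NV(\cdot/\eps)$, and $G_N=G(\cdot/\eps)$ for the scattering functions $G$. For $X=(x_1,\dots,x_k)$, $|X|$ is the norm of $(x_2-x_1,\dots,x_k-x_1)$. We fix $R$ such that $V_{123}=0$ for $|X|>R$.

On the Fock space $\cF$ over $\gH$ we have the vacuum $\Omega$, the number operator $\cN$, the operator $\cK=\dG(h)$, the fields $\Phi(g)=a(g)+a^*(g)$ and the Weyl operators $W(g)=e^{a^*(g)-a(g)}$. We also write $\cK$ for $h_1+\dots+h_k$ on $L^2(\R^{3k})$. The components of $\xi\in\cF$ are $\xi_n$, and $\cF^{\le m}=\1(\cN\le m)\cF$. We set $\ps G_\xi=\ps{\xi,G\xi}$, without normalization. Finally, $\chi,\widetilde\chi\ge0$ are smooth functions with $\chi^2+\widetilde\chi^2=1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.

\section{Scattering energies}\label{sec:scat}

\subsection{Three and four particles}
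Let $\tau$ run over the four triples in $\{1,2,3,4\}$. Define
\begin{equation}\label{eq:nu}
\phi_\tau=F-f_\tau,\qquad\phi=\phi_{123},\qquad\nu=F-1+\sum_\tau\omega_\tau=\phi+\omega_{124}+\omega_{134}+\omega_{234}.
\end{equation}

\begin{lemma}[Scattering solutions]\label{lem:scat}
We have $0<\omega<1$, $0<F\le1$, and
\[
-\Delta\omega=Vf,\qquad\omega\le C(1+|X|)^{-4},\qquad|\nabla\omega|\le C(1+|X|)^{-5}.
\]
On the support of $V_{123}$ we have $|\phi|+|\nu|\le C(1+|x_4-x_1|)^{-4}$. Moreover,
\[
\Delta\nu=\sum_\tau V_\tau\phi_\tau,\qquad\int'\big(\nu^2+|X|^2|\nabla\nu|^2\big)<\infty .
\]
\end{lemma}

\begin{proof}
The relative motion of three particles is a transient Brownian motion in $\R^6$. Hence the time integral in~\eqref{eq:fn} is almost surely finite, and $f^{(n)}>0$. The Markov property gives
\begin{equation}\label{eq:Duhamel}
1-f^{(n)}(X)=\mathbb E_X\int_0^\infty\sum_{i<j<k}(V_{ijk}f^{(n)})(X_t)\dd t .
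\end{equation}
For $n=3$ this says that $\omega$ is the Green potential in $\R^6$ of the bounded, compactly supported function $Vf$. The claims on $\omega$ follow, and $\omega$ is the scattering solution of~\cite[Section 2]{NRT1}.

The inequality $1-\prod_ia_i\le\sum_i(1-a_i)$ for $a_i\in[0,1]$ gives $0\le-\phi\le\omega_{124}+\omega_{134}+\omega_{234}$. This proves the decay of $\phi$ and $\nu$. By~\eqref{eq:Duhamel}, $-\nu$ is the Green potential of $\sum_\tau V_\tau\phi_\tau\in L^1\cap L^2(\R^9)$. So $\nu\in H^2(\R^9)$ by Fourier transform. For $\theta=\min(|X|,n)$ we have
\[
\int'|\nabla(\theta\nu)|^2=\int'|\nabla\theta|^2\nu^2-\int'\theta^2\nu\sum_\tau V_\tau\phi_\tau\le C
\]
uniformly in $n$. Letting $n\to\infty$ gives the last claim.
\end{proof}

\subsection{The effective functionals}\label{sec:onebody}
Let $m=\inf\Vext\ge1$. The diamagnetic inequality~\cite{Sim} and Hardy's inequality give
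\begin{equation}\label{eq:dia}
|e^{-th}g|\le e^{-mt}e^{t\Delta}|g|,\qquad\|\nabla|g|\|_2\le\|h^{1/2}g\|_2,\qquad|x-y|^{-2}\le4h_x .
\end{equation}
The first bound also holds for $h+U$ with $U\ge0$, so that
\begin{equation}\label{eq:sup}
\|g\|_\infty\le C\|(h+U)g\|_2 .
\end{equation}
Let $\cU_M=\{u\in D(h):\|u\|_2=1,\ \|hu\|_2\le M\}$. On this set $\|u\|_\infty$ and $\|\nabla|u|^2\|_2$ are bounded, $\|u\|_8^8$ is Lipschitz for the $L^2$ norm, and
\begin{equation}\label{eq:EN}
N\cE_N(u)=N\Egp(u)-\kappa\sqrt N\|u\|_8^8+O(1).
\end{equation}

Since $h$ has compact resolvent, $\cE_N$ has a minimizer $u_N$. It solves $(h+U)u_N=\mu_Nu_N$ with $0\le U\le\frac b2|u_N|^4$ and $0\le\mu_N\le3e_N\le3\egp$. By~\eqref{eq:sup}, all $u_N$, and likewise all elements of $\Mgp$, lie in a fixed set $\cU_M$. Furthermore,
\begin{equation}\label{eq:wu}
\|w_{u_N}-\mu_Nu_N\|_2\le C\eps,\qquad\text{where }w_u:=hu+\tfrac b2|u|^4u .
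\end{equation}

Minimizing sequences for $\Egp$ are precompact in the form norm of $h$, because both terms of $\Egp$ are weakly lower semicontinuous. Together with Taylor's formula, this shows that~\eqref{eq:growth} holds under the assumption of Theorem~\ref{thm:spec}.

We can now reduce Theorem~\ref{thm:energy} to~\eqref{eq:main}. Let $m_8=\max_{\Mgp}\|u\|_8^8$ and $d_N=\dist(u_N,\Mgp)$. By~\eqref{eq:EN},
\begin{equation}\label{eq:eN}
N(\Egp(u_N)-\egp)-C\sqrt Nd_N-C\le Ne_N-N\egp+\kappa\sqrt Nm_8\le C .
\end{equation}
Hence $(u_N)$ is minimizing for $\Egp$, and $d_N\to0$. Under~\eqref{eq:growth} the left side of~\eqref{eq:eN} is bounded from below. So~\eqref{eq:main} implies the other statements of Theorem~\ref{thm:energy}.

\section{Correlation kernels}\label{sec:kernels}

An \emph{$r$-profile} is a function of $k$ points of the form
\[
\sum_ic_i\,r^{-3(k-1)}\1_{B_i}(x_2-x_1,\dots,x_k-x_1),\qquad c_i\ge0,\quad\sum_ic_i\le C,
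\]
where the $B_i$ are cubes of side $r$. Put $(\alpha_2,\alpha_3,\alpha_4)=(1,\eps,\eps^3)$. For a symmetric function $\sigma$ on $\R^{3k}$, depending on $N$, we write $\sigma\in\cS_k$ if $\|\sigma\|_1\le C\alpha_k$ and $|\sigma|/\alpha_k$ is bounded by an $\eps$-profile. For a kernel $\eta$ of $k$ points and a function $g$ of $j$ points, $1\le j<k$, we set
\[
\eta[g](X)=\int\eta(X,Y)\overline{g(Y)}\dd Y .
\]

\begin{lemma}[Kernel bounds]\label{lem:kernel}
Let $\sigma_k\in\cS_k$ and $\eta_k=-\cK^{-1}\sigma_k$ for $k=2,3,4$. Then, with $L^2$ norms throughout,
\begin{gather}
\|\eta_k\|+\sup_x\|\eta_k(x,\cdot)\|+\|\cK^{1/8}\eta_2\|\le C,\qquad\|\eta_2\|\le Cm^{-1/4},\qquad\|\eta_4\|\le C\eps^{1/2},\label{eq:k1}\\
\|\cK^{1/2}\eta_2\|^2+\|\cK^{1/2}\eta_4\|^2\le C\eps^{-1},\qquad\|\cK^{1/2}\eta_3\|^2\le C\eps^{-2},\label{eq:k2}\\
\|\cK^{1/2}(\eta_k[g])\|\le C\eps^{(k-2)/2}\|g\|.\label{eq:k3}
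\end{gather}
If $g$ depends on $k-1$ points, we also have
\begin{equation}\label{eq:k4}
\|h^{1/2}(\eta_3[g])\|^2\le C\eps^2\|g\|\,\|\cK^{1/2}g\|,\qquad\|h^{1/2}(\eta_4[g])\|^2\le C\eps^4\|\cK^{1/2}g\|^2 .
\end{equation}
The constants depend only on those in the definition of $\cS_k$.
\end{lemma}

\begin{proof}
Write $\eta_k=-\int_0^\infty\sigma^t\dd t$ with $\sigma^t=e^{-t\cK}\sigma_k$, and put $r=\eps+\sqrt t$. The free heat flow at time $t$ maps an $\eps$-profile to a function bounded by an $r$-profile. By~\eqref{eq:dia}, $|\sigma^t|$ is therefore bounded by $\alpha_ke^{-mt}$ times an $r$-profile, and $\|\sigma^t\|_1\le C\alpha_ke^{-mt}$. The same holds if some of the variables evolve only for a time $t/2$. It follows that
\[
\|\sigma^t\|+\sup_x\|\sigma^t(x,\cdot)\|+t^{1/8}\|\cK^{1/8}\sigma^t\|\le\frac{C\alpha_ke^{-mt}}{r^{3(k-1)/2}},\qquad
\ps{\sigma_k,\sigma^t}\le\frac{C\alpha_k^2}{r^{3(k-1)}}.
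\]
Integration in $t$ gives~\eqref{eq:k1} and~\eqref{eq:k2}.

By Schur's test, each function $r^{-3(k-1)}\1_{B_i}$ is the kernel of an operator from $L^2(\R^{3j})$ to $L^2(\R^{3(k-j)})$ of norm at most $Cr^{-3(k-2)/2}$. If $j\ge2$, its support confines $y_1-y_2$ to a ball of radius $Cr$. On that set $g$ has norm at most $Cr\|\cK^{1/2}g\|$, by Hardy's inequality. Using $\|\cK^{1/2}e^{-t\cK/2}\|\le Ct^{-1/2}$ in the variables $X$, we obtain
\[
\|\cK^{1/2}(\eta_k[g])\|\le C\alpha_k\int_0^\infty\frac{e^{-t}}{\sqrt t}\,r^{-3(k-2)/2}\min\big\{\|g\|,\,r\|\cK^{1/2}g\|\big\}\dd t,
\]
where the second entry of the minimum is available only for $j\ge2$. The first entry gives~\eqref{eq:k3}, and the second gives~\eqref{eq:k4} for $k=4$. For $k=3$ we use $r\ge\sqrt t$ and $\int_0^\infty s^{-3/2}\min(a,sa')\dd s=4\sqrt{aa'}$.
\end{proof}

By summation over an orthonormal basis,~\eqref{eq:k3} and~\eqref{eq:k4} extend to functions $g$ with values in a Hilbert space. The next lemma compares $\cK^{-1}$ with the free Green function.

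\begin{lemma}[Comparison with the free problem]\label{lem:free}
Let $p,s,s'$ be real, translation invariant functions of $k$ points with $-\Delta p=s+s'$. Assume that, in the relative coordinates, $p\in H^2\cap L^\infty$ and $s,s'\in L^2$. Put $J^2=\int'(p^2+|X|^2|\nabla p|^2+s'^2)$. If $U=u_1\otimes\dots\otimes u_k$ with $\|u_i\|_\infty+\|h^{1/2}u_i\|\le C$, then
\[
\big\|\cK^{1/2}\big(\cK^{-1}(sU)-pU\big)\big\|\le CJ,\qquad\ps{sU,\cK^{-1}sU}=\int ps|U|^2+O(J^2).
\]
\end{lemma}

\begin{proof}
With $\nabla_A=\nabla+iA$ in each variable, we have in the sense of forms
\[
\cK(pU)-sU=s'U-\nabla p\cdot\nabla_AU+\nabla_A^*(p\nabla_AU)+\sum_i\Vext(x_i)\,pU .
\]
Tested against $g$, each term is bounded by $CJ\|\cK^{1/2}g\|$. For the second term this uses $\|g/|X|\|\le2\|\cK^{1/2}g\|$. This proves the first claim. Expanding the square in it gives
\[
\ps{sU,\cK^{-1}sU}=2\int ps|U|^2-\ps{pU,\cK pU}+O(J^2).
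\]
Finally, $\ps{pU,\cK pU}=\int\nabla p\cdot\nabla(p|U|^2)+O(J^2)=\int ps|U|^2+O(J^2)$.
\end{proof}

\section{Completing the square}\label{sec:square}

In this section $u\in\cU_M$, $\rho=|u|^2$ and $\varphi=\sqrt Nu$. Constants may depend on $M$ but not on $u$. The symbols $c_N\in\R$ and $\ell_N\in\gH$ denote uniformly bounded quantities. They may depend on $N$ and $u$ and change from line to line, but they never depend on the vector $\xi$.

\subsection{Creation polynomials}
For a symmetric kernel of $k$ points put $\hat\eta=\frac1{k!}\int\eta(X)a^*_{x_1}\cdots a^*_{x_k}\dd X$. For a finite sum $p$ of such terms let $\partial_xp=[a_x,p]$ and $\partial_Y=\partial_{y_1}\cdots\partial_{y_j}$. Wick's theorem reads
\begin{equation}\label{eq:Wick}
\|p\,\xi\|^2=\sum_{j\ge0}\frac1{j!}\int_{\R^{3j}}\|(\partial_Yp)^*\xi\|^2\dd Y .
\end{equation}
In particular $\|p\,\xi\|\le C_k\|p\,\Omega\|\,\|(\cN+1)^{k/2}\xi\|$ if $p$ has degree $k$. Errors will be measured by
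\[
\cZ=1+\cN+N^{-1}\cN\cK .
\]

\begin{lemma}\label{lem:T}
Let $\eta_k$ be as in Lemma~\ref{lem:kernel} and $T_x=\partial_x(\hat\eta_2+\hat\eta_3+\hat\eta_4)$. Define the operator $0\le\mathsf m\le C$ by $\ps{g,\mathsf mg}=\|h^{1/2}\eta_2[g]\|^2$. Let $\eps\le\delta\le1$ and $\xi\in\cF^{\le\delta N}$. Then, with norms in $\gH\otimes\cF$,
\begin{equation}\label{eq:T1}
\|h^{1/2}T\xi\|^2=\Big\langle\sum_{k=2}^4\frac{\|\cK^{1/2}\eta_k\|^2}{k!}+\Phi(\ell_N)+\dG(\mathsf m)\Big\rangle_\xi+O\big(\delta^{1/4}\ps\cZ_\xi\big).
\end{equation}
For every projection $Q\le\1(h>\Lambda)$,
\begin{equation}\label{eq:T2}
\|QT\xi\|^2\le C\|\xi\|^2+C\Lambda^{-1}\ps\cZ_\xi .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:Wick} and the symmetry of the kernels,
\[
\|h^{1/2}T\xi\|^2=\sum_{n=1}^4\frac1{n!}\Big\|\sum_j\Gamma_{n,j}\xi\Big\|^2,\qquad
(\Gamma_{n,j}\xi)(X)=\frac1{j!}\int\overline{(\cK_X^{1/2}\eta_{n+j})(X,Y)}\,a_{y_1}\cdots a_{y_j}\xi\dd Y .
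\]
Here $X$ consists of $n$ points, $j\ge0$, and $2\le n+j\le4$. The squares of the terms with $j=0$ give the constant in~\eqref{eq:T1}, and $\|\Gamma_{1,1}\xi\|^2=\ps{\dG(\mathsf m)}_\xi$. By~\eqref{eq:k3} and~\eqref{eq:k4},
\begin{gather*}
\|\Gamma_{2,1}\xi\|^2+\|\Gamma_{3,1}\xi\|^2\le C\eps\ps\cN_\xi,\qquad\|\Gamma_{2,2}\xi\|^2\le C\eps^2\ps{\cN^2}_\xi,\\
\|\Gamma_{1,2}\xi\|^2\le C\eps^2\ps{\cN^2}_\xi^{1/2}\ps{\cN\cK}_\xi^{1/2},\qquad\|\Gamma_{1,3}\xi\|^2\le C\eps^4\ps{\cN^2\cK}_\xi .
\end{gather*}
All of these are $O(\delta^{1/2}\ps\cZ_\xi)$. The Cauchy--Schwarz inequality then controls the cross terms in which both indices $j$ are positive.

The cross term of $\Gamma_{n,0}$ and $\Gamma_{n,j}$ is $2\Re\ps{\hat\ell}_\xi$ for a kernel $\ell$ of $j$ points. By~\eqref{eq:k3}, $\|\ell\|\le C\|\cK^{1/2}\eta_n\|\eps^{(n+j-2)/2}$. By~\eqref{eq:k2} this is $O(1)$ for $(n,j)=(2,1),(3,1)$, and $O(\eps^{1/2})$ for $(n,j)=(2,2)$. This proves~\eqref{eq:T1}.

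The same expansion holds for $\|QT\xi\|^2$, with $Q_1+\dots+Q_n$ in place of $\cK_X$. We bound this operator by $n$ if $j=0$, and by $\cK_X/\Lambda$ otherwise.
\end{proof}

\subsection{The main identity}
For a scalar or Hilbert space valued function of three points put $\|G\|_V^2=\frac16\int V_N\|G\|^2$. By~\eqref{eq:dia},
\begin{equation}\label{eq:V}
V_N\le Ch_x,\qquad\int V_N\dd z\le C\eps\1_{|x-y|\le R\eps}\le C\eps^3h_x,\qquad\int V_N\dd y\dd z\le C\eps^4 .
\end{equation}
Let
\[
\cA=(a_x+\varphi(x))(a_y+\varphi(y))(a_z+\varphi(z))=\cA_0+\cA_1+\cA_2+\cA_3,
\]
where $\cA_j$ contains $j$ annihilation operators. From~\eqref{eq:V},
\begin{equation}\label{eq:Aj}
\begin{aligned}
\|\cA_0\xi\|_V^2&\le CN\|\xi\|^2,&\|\cA_1\xi\|_V^2&\le C\ps\cN_\xi,\\
\|\cA_2\xi\|_V^2&\le C\eps\ps{\cN\cK}_\xi,&\|\cA_3\xi\|_V^2&\le C\ps{\cN^2\cK}_\xi .
\end{aligned}
\end{equation}
Let $\bH$ be the second quantization of $H_N$, with the potential $V_N$ in every sector. Then
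\[
\ps{W(\varphi)^*\bH W(\varphi)}_\xi=\big\langle N\ps{u,hu}+\sqrt N\Phi(hu)+\cK\big\rangle_\xi+\|\cA\xi\|_V^2 .
\]
We compare $\cA$ with the creation polynomial
\[
S=\varphi(x)\varphi(y)\varphi(z)\Big(f_N(x,y,z)+\int\phi_N(x,y,z,w)\varphi(w)a_w^*\dd w\Big).
\]
For $j=0,\dots,3$ we have $\frac16\int V_N\cA_j^*S=\hat\sigma_j'+\hat\sigma''_{j+1}$, where
\begin{align*}
\sigma_j'(X)&=\frac{\varphi^{\otimes j}(X)}{(3-j)!}\int(V_Nf_N)(X,Y)\,|\varphi^{\otimes(3-j)}(Y)|^2\dd Y,\\
\sigma_{j+1}''(X)&=\frac{\varphi^{\otimes(j+1)}(X)}{(3-j)!}\sum_{l=1}^{j+1}\int V_N(X^l,Y)\phi_N(X^l,Y,x_l)\,|\varphi^{\otimes(3-j)}(Y)|^2\dd Y,
\end{align*}
and $X^l$ is $X$ without $x_l$. Put $\sigma_k=\sigma_k'+\sigma_k''$, with $\sigma_0''=\sigma_4'=0$. The decay of $\phi$ in Lemma~\ref{lem:scat} is summable over unit cubes. Counting powers of $\eps$, and using two factors $u\in L^2$ for the $L^1$ norms, we find
\begin{equation}\label{eq:class}
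\sigma_2',\ \eps^{-1}\sigma_2''\in\cS_2,\qquad\sigma_3',\ \eps^{-1}\sigma_3''\in\cS_3,\qquad\sigma_4\in\cS_4 .
\end{equation}
Since $\|\rho(\cdot+y)-\rho\|_2\le C|y|$, we also have
\begin{equation}\label{eq:sigma1}
\|\sigma_1''\|+\big\|\sigma_1'-\tfrac b2\sqrt N|u|^4u\big\|\le C .
\end{equation}

From now on $\eta_k=-\cK^{-1}\sigma_k$, $T$ and $\mathsf m$ are built from these sources. Define
\[
\bB\xi=\big(h^{1/2}(a-T)\xi,\ (\cA-S)\xi\big),\qquad\|\bB\xi\|^2=\|h^{1/2}(a-T)\xi\|^2+\|(\cA-S)\xi\|_V^2 .
\]
We have $\int a_x^*(hT)_x\dd x=-\hat\sigma_2-\hat\sigma_3-\hat\sigma_4$. The cross terms of degree at least two in the two squares therefore cancel, and we get the exact identity
\begin{equation}\label{eq:identity}
\ps\cK_\xi+\|\cA\xi\|_V^2=\|\bB\xi\|^2+\ps{2\sigma_0+\Phi(\sigma_1)}_\xi-\|h^{1/2}T\xi\|^2-\|S\xi\|_V^2 .
\end{equation}

\begin{lemma}[The constant term]\label{lem:const}
Let $\eta_3^\circ=-\omega_N\varphi^{\otimes3}$ and $\eta_4^\circ=\nu_N\varphi^{\otimes4}$. Then
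\begin{equation}\label{eq:circ}
\|\cK^{1/2}(\eta_3-\eta_3^\circ)\|+\|\cK^{1/2}(\eta_4-\eta_4^\circ)\|\le C,
\end{equation}
and
\[
2\sigma_0-\|S\Omega\|_V^2-\sum_{k=2}^4\frac{\|\cK^{1/2}\eta_k\|^2}{k!}=\frac b6N\|u\|_6^6-\kappa\sqrt N\|u\|_8^8+O(1).
\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:free} with $U=u^{\otimes k}$, $s'=0$, and $p=N^{3/2}\omega_N$ or $p=-N^2\nu_N$. Then $sU$ is $\sigma_3'$ or $\sigma_4$, and $J\le C$ by Lemma~\ref{lem:scat}. Also $\|\cK^{-1/2}\sigma_3''\|\le C$, by~\eqref{eq:k2} and~\eqref{eq:class}. This proves~\eqref{eq:circ}.

We have $|\frac1k\sum_i\rho(x_i)^k-\prod_i\rho(x_i)|\le C\sum_{i,j}|\rho(x_i)-\rho(x_j)|^2$, since the polynomial on the left vanishes to second order on the diagonal. Hence, if $G$ is translation invariant and $\int'(1+|X|^2)|G|<\infty$,
\[
\int G(X/\eps)\rho^{\otimes k}(X)\dd X=\eps^{3(k-1)}\Big(\int'G\int\rho^k+O(\eps^2)\Big).
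\]
Put $n_6=N\|u\|_6^6$, $n_8=\sqrt N\|u\|_8^8$, and
\[
I_1=\int'V_{123}f_{123}\,\omega_{124},\qquad I_2=\int'V_{123}\,\phi\,\omega_{124},\qquad I_3=\int'V_{123}\,\phi^2 .
\]
The last two integrands decay like $|x_4-x_1|^{-8}$, so the preceding formula applies to them. By Lemma~\ref{lem:free} and~\eqref{eq:nu} we obtain, up to errors $O(1)$,
\begin{equation}\label{eq:values}
\begin{gathered}
6\sigma_0=n_6\int'Vf,\qquad6\|S\Omega\|_V^2=n_6\int'Vf^2+n_8I_3,\\
\|\cK^{1/2}\eta_3\|^2=-\ps{\eta_3^\circ,\sigma_3'+2\sigma_3''}=n_6\int'Vf\omega+6n_8I_2,\\
\|\cK^{1/2}\eta_4\|^2=-\ps{\eta_4^\circ,\sigma_4}=-4n_8(I_3+3I_2).
\end{gathered}
\end{equation}

For $k=2$ let $v(x-y)=\int Vf\dd z$ and $w(x-y)=\int\omega\dd z$. Then $(-\Delta_x-\Delta_y)w=v$ and $\int vw=I_1$. Moreover $w\le C(1+|x|)^{-1}$ and $|\nabla w|\le C(1+|x|)^{-2}$. Put $s=\eps^{-3}v((x-y)/\eps)$ and $U=(\rho u)\otimes u$. The function $\sigma_2'-sU$ arises from the difference $\rho(z)-\rho(x)$. It is supported in $|x-y|\le R\eps$ and has $L^2$ norm $O(\eps^{-1/2})$. Hardy's inequality and~\eqref{eq:class} thus give $\|\cK^{-1/2}(\sigma_2-sU)\|\le C\eps^{1/2}$. We apply Lemma~\ref{lem:free} with $p=\chi(|x-y|)\eps^{-1}w((x-y)/\eps)$, for which $J\le C$. In view of~\eqref{eq:k2},
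\[
\|\cK^{1/2}\eta_2\|^2=\int ps\,\rho(x)^3\rho(y)\dd x\dd y+O(1)=n_8I_1+O(1).
\]

In the sum, the coefficient of $n_6$ is $\frac16\int'Vf(2-f-\omega)=b/6$. That of $n_8$ is
\[
-\frac{I_3}6-\frac{I_1}2-I_2+\frac{I_3+3I_2}6=-\frac{I_1+I_2}2=-\kappa .\qedhere
\]
\end{proof}

With $w_u$ from~\eqref{eq:wu}, put
\[
\bG_u=W(\varphi)^*\bH W(\varphi)-N\cE_N(u)-\sqrt N\Phi(w_u).
\]

\begin{proposition}\label{prop:G}
There is $\delta_0>0$ such that, for $\eps\le\delta\le\delta_0$ and $\xi\in\cF^{\le\delta N}$,
\begin{gather}
\ps{\bG_u}_\xi=\|\bB\xi\|^2+\ps{c_N+\Phi(\ell_N)-\dG(\mathsf m)}_\xi+O\big(\delta^{1/4}\ps\cZ_\xi\big),\label{eq:G}\\
\ps\cZ_\xi\le C\ps{\cN+1}_\xi+C\delta\|\bB\xi\|^2.\label{eq:Z}
\end{gather}
\end{proposition}

\begin{proof}
On the support of $V_N$ we have $\int|\phi_N|\dd w\le C\eps^3$. Also $\int V_N|\phi_N|\dd x\dd y\dd z\le C\eps^7$. So~\eqref{eq:Wick} and Schur's test give
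\begin{equation}\label{eq:S}
\|S\xi\|_V^2=\big\langle\|S\Omega\|_V^2+\Phi(\ell_N)\big\rangle_\xi+O\big(\eps^2\ps\cN_\xi\big).
\end{equation}
Insert this and~\eqref{eq:T1} in~\eqref{eq:identity}. Lemma~\ref{lem:const},~\eqref{eq:sigma1} and~\eqref{eq:EN} then give~\eqref{eq:G}.

For~\eqref{eq:Z} we write $a=(a-T)+T$ and apply~\eqref{eq:T1} to each $\xi_n$:
\begin{align*}
\ps{\cN\cK}_\xi=\|(\cN+1)^{1/2}h^{1/2}a\xi\|^2&\le C\delta N\|\bB\xi\|^2+C\sum_n(n+1)\ps{N+\cZ}_{\xi_n}\\
&\le CN\big(\delta\|\bB\xi\|^2+\ps{\cN+1}_\xi+\delta\ps\cZ_\xi\big).
\end{align*}
The last term can be absorbed if $\delta_0$ is small.
\end{proof}

\begin{corollary}[Lower bound on the whole Fock space]\label{cor:key}
There are $c,C>0$ such that, for all $u\in\cU_M$, all $\Lambda\ge1$ and all projections $Q\le\1(h>\Lambda)$,
\[
\bG_u\ge c\Lambda\,\dG(Q)+c\min(\cN/N,1)\,\cK-C\cN-C\Lambda .
\]
\end{corollary}

\begin{proof}
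Fix a small $\delta$. On $\cF^{\le\delta N}$, Proposition~\ref{prop:G} gives $\bG_u\ge\frac12\bB^*\bB-C(\cN+1)$. The claim follows there from~\eqref{eq:Z},~\eqref{eq:T2} and
\[
\Lambda\ps{\dG(Q)}_\xi\le2\|\bB\xi\|^2+2\Lambda\|QT\xi\|^2 .
\]
On the subspace $\cN\ge\delta N/2$ we drop $\|\cA\xi\|_V^2$ and get $\bG_u\ge\cK-C\cN$, which also implies the claim.

To join the two bounds we localize the particle number, as in~\cite{LNSS}. For a Hermitian form $G$ and a real function $\theta$,
\begin{equation}\label{eq:IMS}
\ps G_{\theta(\cN)\xi}-\Re\ps{\theta(\cN)^2\xi,G\xi}=-\frac12\sum_{n,n'}(\theta(n)-\theta(n'))^2\ps{\xi_n,G\xi_{n'}} .
\end{equation}
Take $G=\bG_u$, and $\theta=\chi(\cdot/\delta N)$ or $\widetilde\chi(\cdot/\delta N)$. Only terms with $0<|n-n'|\le3$ and $\delta N/4\le n,n'\le2\delta N$ contribute, so $\cA_3^*\cA_3$ does not appear. On these sectors~\eqref{eq:Aj} bounds $\cA_3^*\cA_3$ by $CN^2\cK$ and the other $\cA_j^*\cA_j$ by $CN^{1/2}\cK$. The localization error is thus at most $CN^{-3/4}\cK\1(\cN\ge\delta N/4)$, and it can be absorbed.
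\end{proof}

\section{Energy lower bound}\label{sec:lower}

\subsection{Localization of the number of excitations}
For $u\in\cU_M$ let $q=1-|u\rangle\langle u|$, and let $\cF_+\subset\cF$ be the Fock space over $q\gH$. Following~\cite{LNSS}, we identify $\xi\in\cF_+^{\le N}$ with $\sum_n((N-n)!)^{-1/2}a^*(u)^{N-n}\xi_n\in\gH^N$. This map is unitary. It turns $\sum_iq_i$ into $\cN$, and $H_N$ into the operator $\bH_u$ with
\begin{equation}\label{eq:Hu}
\ps{\bH_u}_\xi=\|h^{1/2}(a+\varphi\vartheta_1)\xi\|^2+\Big\|\sum_{j=0}^3\cA_j\vartheta_{3-j}\xi\Big\|_V^2,\qquad\vartheta_i=\prod_{l=0}^{i-1}\Big(1-\frac{\cN+l}N\Big)_+^{1/2}.
\end{equation}

\begin{lemma}\label{lem:IMS}
Let $1\le K\le N$. Let $\theta$ have Lipschitz constant $O(1/K)$ and be constant on $[0,K/2]$ and on $[K,\infty)$. For $G=\bH_u$, the right side of~\eqref{eq:IMS} is bounded in absolute value by
\[
CK^{-2}(1+\eps K)\ps{\bH_u}_{\xi'},
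\]
where $\xi'\in\cF_+^{\le N}$ is any vector with $\xi'_n=\xi_n$ for $n\ge K/2-3$.
\end{lemma}

\begin{proof}
The operator $\bH_u$ is nonnegative and changes $\cN$ by at most three. So it suffices to show that $\sum_{n\le K+3}\ps{\bH_u}_{\xi'_n}\le C(1+\eps K)\ps{\bH_u}_{\xi'}$. Since $h\ge1$, we have $N+\cK\le C\bH_u$. With~\eqref{eq:Aj} this bounds all terms except those with $\cA_3$. For them we write
\[
\cA_3\xi'_n=\Big(\sum_{j\le3}\cA_j\vartheta_{3-j}\xi'\Big)_{n-3}-\sum_{j\le2}\cA_j\vartheta_{3-j}\xi'_{n-3+j}
\]
and use~\eqref{eq:Hu} for the first term.
\end{proof}

\subsection{The energy near a minimizer}

\begin{proposition}\label{prop:local}
There is $M$ with the following property. For every $u_0\in\Mgp$ and $\varrho>0$ there are $\delta,C>0$ such that, for $0\le t\le1$, on the subspace $\cN^\perp\le\delta N$ of $\gH^N$,
\[
H_N-t\cN^\perp\ge N\inf\big\{\cE_N(u)-2t\|q_0u\|^2:u\in\cU_M,\ \|q_0u\|\le\varrho\big\}-C .
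\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be large and independent of $N$. Let $P$ project on the span of $u_0$ and $\1(h\le\Lambda)\gH$. Put $Q=1-P$ and $d=\operatorname{rank}P$. Constants that may depend on $P$ are written $C_P$.

\medskip\noindent\textbf{Step 1: Choice of the condensate.}
For a unit vector $e\in P\gH$, let $u_e$ minimize $\Egp$ on the unit sphere of $\C e\oplus Q\gH$, with $\ps{e,u_e}\ge0$. Then
\begin{equation}\label{eq:ue}
w_{u_e}=\mu_eu_e+r_e,\qquad r_e\in P\gH\ominus\C e,\qquad0\le\mu_e\le3\Egp(e).
\end{equation}
If $\|q_0e\|\to0$, then $\Egp(u_e)\le\Egp(e)\to\egp$. So $u_e$ approaches $\Mgp$ in the form norm. Since $P$ has finite rank, $r_e\to0$ in $L^2$.

Call $e$ \emph{good} if $\|q_0e\|^2\le4\delta$. We take $\delta\le1/4$ so small, depending on $P$, that $\|r_e\|\le1$ and $\mu_e\le3\egp+1$ for good $e$. By~\eqref{eq:sup}, $u_e\in\cU_M$ with $M$ independent of $\Lambda$ and $u_0$. In particular $\|Qu_e\|\le M/\Lambda$. For large $\Lambda$ and small $\delta$ we get $\|Pu_e\|\ge\frac12$ and $\|q_0u_e\|\le\varrho$.

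\medskip\noindent\textbf{Step 2: Substitution by complex numbers.}
Let $\Psi$ be a unit vector in the subspace $\cN^\perp\le\delta N$. Write $\cF=\cF(P\gH)\otimes\cF(Q\gH)$. For $z\in P\gH$ let $|z\rangle$ be the coherent state, and $\Psi_z=(|z\rangle\langle z|\otimes1)\Psi$. We normalize Lebesgue measure so that $\int|z\rangle\langle z|\dd z=1$.

Integration over $z$ puts the modes of $P\gH$ in anti-normal order. Thus $\int\ps{\dG(B)}_{\Psi_z}\dd z=\ps{\dG(B)}_\Psi+\operatorname{Tr}PB$, and
\[
\int\|a_{x_1}\cdots a_{x_k}\Psi_z\|^2\dd z=\Big\|\prod_{i=1}^k\Big(a_{x_i}+\sum_{l=1}^d\psi_l(x_i)c_l^*\Big)\Psi\otimes\Omega\Big\|^2 .
\]
Here $(\psi_l)$ is an orthonormal basis of $P\gH\subset L^\infty$, and the $c_l^*$ create auxiliary bosons. Terms with different numbers of auxiliary bosons are orthogonal. Let
\[
\cY=\eps\int_{|x-y|\le R\eps}a_x^*a_y^*a_xa_y\dd x\dd y .
\]
With~\eqref{eq:V} we get $\int\ps\bH_{\Psi_z}\dd z\le\ps{H_N}_\Psi+C_P(1+\ps\cY_\Psi)$ and $\ps\cY_\Psi\le\int\ps\cY_{\Psi_z}\dd z$. Hence
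\begin{equation}\label{eq:cnumber}
\ps{H_N-t\cN^\perp}_\Psi\ge\int\ps{\bH-t\,\dG(q_0)-C_P\cY}_{\Psi_z}\dd z-C_P .
\end{equation}

Write $z=se$ with $s=\|z\|$, and let $n$ be the number of particles in $Q\gH$. The vectors $\Psi_z$ define a joint probability law for $(s,e,n)$, with $n\le\delta N$. Since $\Psi$ has exactly $N$ particles, the conditional law of $s^2$ given $(e,n)$ is the Gamma law with shape $N-n+d$. Likewise $\|q_0z\|^2$ follows a mixture of Gamma laws with shapes at most $\delta N+d$. So $s^2\ge N/2$ and $\|q_0z\|^2\le2\delta N$ outside a set of exponentially small probability. Hence $e$ is good outside such a set. The other directions contribute at least $-1$ to~\eqref{eq:cnumber}, because $\bH\ge0$, $\cY\le\cN^2$ and $\int\ps{\cN^4}_{\Psi_z}\dd z\le CN^4$.

\medskip\noindent\textbf{Step 3: A fixed good direction.}
Let $u=u_e$ and $W=W(\sqrt Nu)$. Let $\ps\cdot_e$ be the expectation in $W^*\Psi_{se}$, integrated against $s^{2d-1}\dd s$ and normalized. Let $\mathbb E$ be the expectation over $(s,n)$ given $e$.

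The vectors $W^*\Psi_{se}$ have no particle in $P\gH\ominus\C e$, so $\ps{\Phi(r_e)}_e=0$. The operator $W^*\cN W=\cN+\sqrt N\Phi(u)+N$ has mean $\mathbb E(s^2+n)=N+d$. By~\eqref{eq:ue},
\begin{equation}\label{eq:linear}
\sqrt N\ps{\Phi(w_u)}_e=\mu_e\big(d-\ps\cN_e\big).
\end{equation}

Next, $\ps\cN_e=\ps{\dG(Q)}_e+\mathbb E(s-\sqrt N\|Pu\|)^2$. With $g=\sqrt NQu$ we have
\[
\big|s-\sqrt N\|Pu\|\big|\le2\eps\big|s^2-N+\|g\|^2\big|\le2\eps|s^2-N+n|+4\big|\sqrt n-\|g\|\big| .
\]
The first term on the right has bounded second moment. For the second, the inequality $\Phi(g)\le2\|g\|(\dG(Q)+1)^{1/2}$ gives $\mathbb E(\sqrt{n+1}-\|g\|)^2\le\ps{\dG(Q)}_e+1$. Therefore, with an absolute constant $C_0$ and for large $N$,
\begin{equation}\label{eq:radial}
\ps\cN_e\le C_0\big(1+\ps{\dG(Q)}_e\big).
\end{equation}

By the Cauchy--Schwarz inequality,
\[
W^*\dG(q_0)W\le2N\|q_0u\|^2+2\cN,\qquad W^*\cY W\le C(1+\eps^2\cN+\cY).
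\]
Using $\cY\le C\eps^3\cN\cK$ for $\cN\le N^{5/4}$, and $\cY\le\cN^2$ otherwise, we get
\[
\cY\le CN^{-1/4}\min(\cN/N,1)\,\cK+(\cN/N)^{10}.
\]
Moreover $\ps{\cN^{10}}_e\le CN^{10}$. Corollary~\ref{cor:key} and~\eqref{eq:linear} now give, for large $N$,
\[
\ps{W^*(\bH-t\,\dG(q_0)-C_P\cY)W}_e\ge N\cE_N(u)-2tN\|q_0u\|^2+c\Lambda\ps{\dG(Q)}_e-C\ps\cN_e-C_P' .
\]
Here $c$ and $C$ do not depend on $\Lambda$. We choose $\Lambda\ge CC_0/c$ and use~\eqref{eq:radial}. Then we bound the right side by the infimum over $u$ and integrate over good $e$ in~\eqref{eq:cnumber}.
\end{proof}

\subsection{Conclusion of the lower bound}
Let $\Psi_N$ be normalized with $\ps{H_N}_{\Psi_N}=E_N+\lambda_N$ and $\lambda_N=o(N)$. Consider a subsequence along which~\eqref{eq:deF} holds. Fix $u_0$ in the support of $\mathsf P$ and $\varrho>0$, and take $\delta$ from Proposition~\ref{prop:local}.

By~\eqref{eq:deF}, the moments of $\cN^\perp/N$ converge to those of $\|q_0u\|^2$ under $\mathsf P$. Hence the norm of $\Psi_N'=\chi(\cN^\perp/\delta N)\Psi_N$ has a positive limit. Lemma~\ref{lem:IMS} and $H_N\ge E_N$ give $\ps{H_N-E_N}_{\Psi_N'}\le\lambda_N+C\eps$. By Proposition~\ref{prop:local} with $t=0$, along the subsequence,
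\begin{equation}\label{eq:lower}
E_N+C\lambda_N\ge N\inf\big\{\cE_N(u):u\in\cU_M,\ \|q_0u\|\le\varrho\big\}-C .
\end{equation}
Apply this to ground states. By Theorem~A, every subsequence has a further subsequence on which $E_N-Ne_N$ is bounded from below. Thus $E_N\ge Ne_N-C$.

\section{Energy upper bound}\label{sec:upper}

We first pass from the Weyl displacement to a fixed particle number.

\begin{lemma}\label{lem:fixed}
Let $u\in\cU_M$ and $\mu_u=\ps{u,w_u}$. For $\xi\in\cF_+^{\le N^{9/20}}$,
\begin{multline*}
\ps{\bH_u-N\cE_N(u)}_\xi=\|\bB\xi\|^2+\big\langle c_N+\Phi(\ell_N+\sqrt Nqw_u)-\dG(\mathsf m+\mu_u)\big\rangle_\xi\\
+o(1)\big(\|\bB\xi\|^2+\ps{\cN+1}_\xi\big).
\end{multline*}
\end{lemma}

\begin{proof}
If each $\vartheta_i$ is replaced by $1$, then~\eqref{eq:Hu} becomes the form of $W(\varphi)^*\bH W(\varphi)$. To that form we apply Proposition~\ref{prop:G} with $\delta=\eps$. It remains to compute the difference, using $|\vartheta_i-1|\le C(\cN+1)/N$.

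The kinetic terms differ by $-\ps{u,hu}\ps\cN_\xi+O(\eps\ps{(\cN+1)^{3/2}}_\xi)$. For the interaction, put $\mathcal D_j=\cA_j(\vartheta_{3-j}-1)$. By~\eqref{eq:Aj},
\[
\|\mathcal D_0\xi_n\|_V^2\le C\eps^2(n+1)^2\|\xi_n\|^2,\qquad\|\mathcal D_j\xi_n\|_V^2\le C\eps^3(n+1)^2\ps\cZ_{\xi_n}\quad(j=1,2).
\]
Write $\cA=(\cA-S)+S$. Up to the allowed error, the interaction terms then differ by $2\Re\sum_{j\le2}\ps{S\xi,\mathcal D_j\xi}_V$. By~\eqref{eq:S}, $\|S\xi_n\|_V\le C\eps^{-1}\|\xi_n\|$. Summing over sectors, we see that the terms $j=1,2$ are $O((\eps N^{9/20})^{1/2}\ps\cZ_\xi)$. Finally, $\vartheta_3-1=-\frac3{2N}(\cN+1)+O((\cN+1)^2/N^2)$. So the term $j=0$ is
\[
2\Re\ps{(\sigma_0+a^*(\sigma_1''))\xi,(\vartheta_3-1)\xi}=\big(-\tfrac b2\|u\|_6^6+o(1)\big)\ps{\cN+1}_\xi .
\]
We conclude with~\eqref{eq:Z}.
\end{proof}

Adding a constant to $\Vext$ changes neither our statements nor the minimizers. The constants in~\eqref{eq:class} depend only on $V$ and $\|u\|_\infty$. By~\eqref{eq:k1} we may therefore assume that $\|\eta_2\|\le1/8$ whenever $u$ minimizes $\cE_N$ or $\Egp$.

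Let $u$ be such a minimizer. Let $v\in D(h)$ be independent of $N$ and orthogonal to $u$, and let $\theta=-\cK^{-1}\tau$ with $\eps^{-1}\tau\in\cS_3$. The parameters $v$ and $\theta$ are needed only in Section~\ref{sec:spec}. With $n_*=(\log N)^2$, define
\[
\Xi(v,\theta)=\1(\cN\le n_*)\,e^p\,\Omega,\qquad p=a^*(v)+\hat\eta_2'+\hat\eta_3'+\hat\eta_4',
\]
where $\eta_k'=q^{\otimes k}\eta_k$ for $k=2,4$, and $\eta_3'=q^{\otimes3}(\eta_3+\theta)$. In each sector the exponential is a finite sum.

\begin{lemma}[Trial states]\label{lem:trial}
The vector $\Xi=\Xi(v,\theta)\in\cF_+$ satisfies $\Xi_0=1$, $\|\Xi_n\|\le C2^{-n}$, and
\[
\bB\Xi=\mathbf R\,\Xi+\big(h^{1/2}\partial\hat\theta\;\Xi,\ \theta\,\Xi\big)+o(1).
\]
Here $\mathbf R$ is a vector-valued creation polynomial of degree at most three, independent of $\theta$, with $\|\mathbf R\Omega\|\le C$. In particular $\|\bB\Xi\|\le C$.
\end{lemma}

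\begin{proof}
For $k=3,4$ let $m_n$ be the norm of $\hat\eta_k'$ on the $n$-th sector, and $m_n=0$ for $n<0$. The adjoint of $\hat\eta'_k$ has norm $m_{n-k}$ on the $n$-th sector. So~\eqref{eq:Wick} and~\eqref{eq:k3} give $m_n^2\le m_{n-k}^2+C+C\eps n^3$, and $m_n^2\le C(n+1)$ for $n\le n_*$. The identity $n\Xi_n=a^*(v)\Xi_{n-1}+\sum_kk\hat\eta_k'\Xi_{n-k}$ then yields
\[
\|\Xi_n\|\le\tfrac18\|\Xi_{n-2}\|+Cn^{-1/2}\max_{1\le k\le4}\|\Xi_{n-k}\| .
\]
By induction, $\|\Xi_n\|\le C2^{-n}$.

Since $q$ is bounded on the form domain of $h$, every symmetric kernel satisfies $\|\cK^{1/2}(1-q^{\otimes k})\eta\|\le C\|\cK^{1/2}(\eta[u])\|$. By~\eqref{eq:k3},
\begin{equation}\label{eq:proj}
\|\cK^{1/2}(1-q^{\otimes k})\eta_k\|\le C,\qquad\|\cK^{1/2}(1-q^{\otimes3})\theta\|\le C\eps .
\end{equation}
By Lemma~\ref{lem:kernel}, $\|\theta\|\le C\eps$ and $\|\cK^{1/2}\theta\|\le C$, and $x\mapsto\|\partial_xp\,\Omega\|$ is bounded in $L^2\cap L^\infty$.

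On $e^p\Omega$, the operator $a_x$ acts as multiplication by $\partial_xp$, and $\cA$ acts as multiplication by
\begin{equation}\label{eq:Ap}
\partial_x\partial_y\partial_zp+\sum_{\rm cyc}(\partial_x\partial_yp)(\varphi(z)+\partial_zp)+\prod_{w\in\{x,y,z\}}(\varphi(w)+\partial_wp).
\end{equation}
The truncation affects these rules only in the sectors above $n_*-3$, where all terms are $O(N^C2^{-n_*})=o(1)$. The claim on the first component of $\bB\Xi$ thus follows from~\eqref{eq:proj}.

By~\eqref{eq:V} and~\eqref{eq:k2}, the terms of~\eqref{eq:Ap} that are nonlinear in $p$ contribute $O(\eps^3\eps^{-2}+\eps^4N)=o(1)$ to the squared $V$-norm. The rest is $\varphi^{\otimes3}+D_3p+D_2p+D_1p$, where
\[
D_3=\partial_x\partial_y\partial_z,\qquad D_2=\sum_{\rm cyc}\varphi(z)\partial_x\partial_y,\qquad D_1=\sum_{\rm cyc}\varphi(y)\varphi(z)\partial_x .
\]
For any creation polynomial $p'$ of degree at most four,~\eqref{eq:V} gives
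\[
\|D_3p'\,\Omega\|_V+\eps^{-1/2}\|D_2p'\,\Omega\|_V\le C\|\cK^{1/2}p'\Omega\|,\qquad\|D_1p'\,\Omega\|_V\le C\|p'\Omega\| .
\]
By~\eqref{eq:nu}, $S=\varphi^{\otimes3}+D_3(\hat\eta_3^\circ+\hat\eta_4^\circ)+D_2\hat\eta_3^\circ$. So, up to $o(1)$, $\cA-S$ acts on $\Xi$ as
\[
D_3(\hat\eta_3'-\hat\eta_3^\circ+\hat\eta_4'-\hat\eta_4^\circ)+D_2(p-\hat\eta_3^\circ)+D_1p .
\]
Each term is bounded, by~\eqref{eq:k1},~\eqref{eq:k2},~\eqref{eq:circ} and~\eqref{eq:proj}. The part that depends on $\theta$ is $\theta+o(1)$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:energy}]
Take $u=u_N$ and $\xi=\Xi(0,0)$. By~\eqref{eq:wu}, $\sqrt Nqw_u$ is bounded. Lemmas~\ref{lem:fixed} and~\ref{lem:trial} give $\ps{\bH_u-Ne_N}_\xi\le C$, while $\|\xi\|\ge1$. Hence $E_N\le Ne_N+C$. With Section~\ref{sec:lower} this proves~\eqref{eq:main}, and the rest follows from~\eqref{eq:eN}.
\end{proof}

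\section{Convergence of ground states}\label{sec:states}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Let $u_0$ be in the support of $\mathsf P$. We use~\eqref{eq:lower} with $\lambda_N=o(\sqrt N)$, and~\eqref{eq:EN}. This gives
\[
E_N\ge N\egp-\kappa\sqrt N\big(\|u_0\|_8^8+C\varrho\big)-o(\sqrt N),
\]
with $C$ independent of $\varrho$. Comparing with~\eqref{eq:two} and letting $\varrho\to0$, we get $\|u_0\|_8^8\ge m_8$.
\end{proof}

\begin{proof}[Proof of the operator inequality in Theorem~\ref{thm:spec}\,(i)]
By~\eqref{eq:growth} and~\eqref{eq:EN}, for $u\in\cU_M$,
\[
N\cE_N(u)-N\cE_N(u_0)\ge cN\|q_0u\|^2-C\sqrt N\|q_0u\|-C\ge\tfrac c2N\|q_0u\|^2-C .
\]
For small $t>0$, Proposition~\ref{prop:local} therefore gives $H_N\ge N\cE_N(u_0)+t\cN^\perp-C$ on the subspace $\cN^\perp\le\delta N$. On the subspace $\cN^\perp\ge\delta N/2$ we have $H_N\ge N(\egp+c')$ for some $c'>0$ and large $N$, since otherwise Theorem~A would be violated. By Lemma~\ref{lem:IMS},
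\[
(1+CN^{-3/2})H_N\ge N\cE_N(u_0)+c\,\cN^\perp-C .
\]
Since $E_N\le N\cE_N(u_0)+C$, we conclude that
\begin{equation}\label{eq:BEC}
H_N\ge E_N+c\,\cN^\perp-C,\qquad E_N=N\cE_N(u_0)+O(1).
\end{equation}
This also gives the upper bound on the depletion. The lower bound is proved in Step~2 below.
\end{proof}

\section{Excitation spectrum}\label{sec:spec}

We keep the assumption of Theorem~\ref{thm:spec} and take $u=u_0$, so that $qw_u=0$ and $\mu_u=\mu$. It suffices to prove the remaining claims along a subsequence of any given subsequence.

Call a sequence of vectors $\xi\in\cF_+^{\le N^{9/20}}$ \emph{tame} if $\|\bB\xi\|^2+\ps{\cN+1}_\xi$ is bounded in $N$. By~\eqref{eq:Z}, $\ps\cZ_\xi$ is then bounded too. Let $\mathfrak q\ge0$ be the form of $\bH_u-E_N$. For tame $\xi,\xi'$, Lemma~\ref{lem:fixed},~\eqref{eq:BEC} and polarization give
\begin{equation}\label{eq:form}
\mathfrak q(\xi,\xi')=\ps{\bB\xi,\bB\xi'}+\ps{\xi,\mathcal Q\xi'}+o(1),\qquad\mathcal Q=c_N+\Phi(\ell_N)-\dG(\mathsf m+\mu).
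\end{equation}

\medskip\noindent\textbf{Step 1: Limits of tame sequences.}
By~\eqref{eq:k1} we may assume that $\eta_2$ converges in $L^2$ and that $\|\eta_3\|^2/6\to t$. We have $t>0$: indeed $cN\le\|\cK^{1/2}\eta_3\|^2\le\|\eta_3\|\|\sigma_3\|$ by~\eqref{eq:values}, and $\|\sigma_3\|\le CN$. For a tame sequence we write $\xi\leadsto\zeta$ if $\xi$ converges weakly to $e^{-t/2}\zeta$. Then $\zeta\in D(\cN^{1/2})$. We claim that $\xi\leadsto\zeta$ and $\xi'\leadsto\zeta'$ imply
\begin{equation}\label{eq:iso}
\ps{\xi,\xi'}\to\ps{\zeta,\zeta'},\qquad\ps{\xi,a(v)\xi'}\to\ps{\zeta,a(v)\zeta'}\quad(v\in\gH).
\end{equation}

To see this, let $p=\hat\eta_2+\hat\eta_3+\hat\eta_4$ and define $\psi=e^{-p}\xi$ sector by sector. Since $a_x\psi=e^{-p}(a_x-T_x)\xi$, each $\psi_n$ is bounded in the form domain of $\cK$, and hence precompact. So is each component of $e^{-\hat\eta_3}\xi=e^{\hat\eta_2+\hat\eta_4}\psi$. By~\eqref{eq:k3}, on each sector, $\hat\eta_3^{\,*}\to0$ strongly, while $[\hat\eta_3^{\,*},\hat\eta_3]\to t$ and $[a(v),\hat\eta_3]\to0$ in norm. The first fact shows that $e^{-\hat\eta_3}\xi$ and $\xi$ have the same weak limit in each sector. Therefore
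\[
\xi_n=e^{-t/2}\sum_l\frac1{l!}\hat\eta_3^{\,l}\zeta_{n-3l}+o(1).
\]
The commutators give $\ps{\hat\eta_3^{\,l}\zeta_n,\hat\eta_3^{\,l'}\zeta'_{n'}}\to\delta_{ll'}\,l!\,t^l\ps{\zeta_n,\zeta'_{n'}}$, and similarly with $a(v)$ inserted. The bound on $\ps\cN_\xi$ controls the tails of the sum over sectors, and~\eqref{eq:iso} follows.

The tame sequences $\Xi(v,0)$ converge weakly to $e^{a^*(v)+\hat\eta}\Omega$, where $\eta=\lim q^{\otimes2}\eta_2$. These limits depend continuously on $v\in q\gH$, and $W(v)e^{\hat\eta}\Omega$ is a multiple of $e^{a^*(v-\eta[v])+\hat\eta}\Omega$. As the Weyl operators act irreducibly, the limits span a dense subspace of $\cF_+$.

\medskip\noindent\textbf{Step 2: Eigenvectors.}
By Step~1,~\eqref{eq:form} and the min-max principle, $E_N^{(j)}-E_N$ is bounded for each $j$. We may assume that it converges to $\lambda_j$. Let $\psi^j$ be orthonormal eigenvectors of $\bH_u$. For $1\ll K\le\sqrt N$ and $\theta\in\{\widetilde\chi,1-\chi\}$, put
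\[
r_\theta(K)=\ps{\bH_u-E_N^{(j)}}_{\theta(\cN/K)\psi^j}.
\]
By~\eqref{eq:IMS} and Lemma~\ref{lem:IMS}, $r_\theta(K)\le CNK^{-2}$. By~\eqref{eq:BEC}, $\bH_u\le CNK^{-1}(\bH_u-E_N^{(j)})$ on the subspace $\cN\ge K/8$. Lemma~\ref{lem:IMS} with $\xi'=\widetilde\chi(4\cN/K)\psi^j$ thus also gives $r_\theta(K)\le CNK^{-3}r_{\widetilde\chi}(K/4)$. Using this twice with $K=N^{2/5}$, we get $r_{1-\chi}(N^{2/5})\le CN^{-1/5}$.

By~\eqref{eq:BEC} again, $\xi^j=\chi(\cN/N^{2/5})\psi^j$ differs from $\psi^j$ by $o(1)$ in the norm of the form $\mathfrak q+1$. Hence $\xi^j$ is tame by Lemma~\ref{lem:fixed}, and for every tame $\xi'$,
\begin{equation}\label{eq:EL}
\mathfrak q(\xi^j,\xi')=\lambda_j\ps{\xi^j,\xi'}+o(1).
\end{equation}

We may assume that $\xi^j\leadsto\zeta_j$. By~\eqref{eq:iso} the $\zeta_j$ are orthonormal. In particular $\limsup|\psi^1_0|^2\le e^{-t}$, and so $\liminf\ps\cN_{\psi^1}\ge1-e^{-t}>0$. Any ground state can be taken as $\psi^1$, so this completes the proof of Theorem~\ref{thm:spec}\,(i).

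We have $\lambda_j\to\infty$. Otherwise, for $j(N)\to\infty$ slowly, $\xi^{j(N)}$ would be tame and weakly null with norm tending to one, against~\eqref{eq:iso}. If $\xi\leadsto\zeta$, the spectral theorem and~\eqref{eq:iso} give $\|\zeta\|^2-\sum_{j<J}|\ps{\zeta_j,\zeta}|^2\le C/\lambda_J$. By the last part of Step~1, $(\zeta_j)$ is an orthonormal basis of $\cF_+$.

\medskip\noindent\textbf{Step 3: Scattering of an excitation on the condensate.}
Fix $g\in D(h)$ orthogonal to $u$, and let $G=\sum_{\rm cyc}g(x)\varphi(y)\varphi(z)$, so that $\|G\|_V\le C$. We claim that, for a bounded sequence $\gamma_N\in\C$ and all $i,j$,
\begin{equation}\label{eq:dress}
\ps{(\cA-S)\xi^i,G\xi^j}_V=\big\langle\xi^i,\big(a^*(\tfrac32b|u|^4g)+\gamma_N\big)\xi^j\big\rangle+o(1).
\end{equation}

Write $\frac16\int V_N\cA^*f_NG=\sum_{k=0}^3\hat\tau_k$, with
\[
\tau_k(X)=\frac1{(3-k)!}\int(V_Nf_NG)(X,Y)\,\overline{\varphi^{\otimes(3-k)}(Y)}\dd Y .
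\]
Then $\tau_1\to\frac32b|u|^4g$ in $L^2$, and $\eps^{-1}\tau_k\in\cS_k$ for $k=2,3$. Let $\theta_k=-\cK^{-1}\tau_k$. By~\eqref{eq:k2}, $\|\cK^{1/2}\theta_2\|\to0$. Lemma~\ref{lem:free} with $p=N\omega_N$, together with~\eqref{eq:V}, gives $\|\theta_3+\omega_NG\|_V\to0$.

Let $\Xi=\Xi(v,0)$. The sequence $\xi'=\Xi(v,\theta_3)-\Xi$ is tame, and $\|(\cN+1)^k\xi'\|\to0$ for all $k$ by dominated convergence. Hence $\ps{\bB\xi^i,\bB\xi'}\to0$, by~\eqref{eq:form} and~\eqref{eq:EL}. With $T'=\partial(\hat\theta_2+\hat\theta_3)$, Lemma~\ref{lem:trial} gives $\bB\xi'=(h^{1/2}T'\Xi,-\omega_NG\,\Xi)+o(1)$. Therefore
\[
\ps{(\cA-S)\xi^i,G\Xi}_V=\ps{(\cA-S)\xi^i,f_NG\,\Xi}_V+\ps{h^{1/2}(a-T)\xi^i,h^{1/2}T'\Xi}+o(1).
\]
We examine the terms on the right.
\begin{itemize}
\item The terms with $\cA$ and $a$ add up to $\ps{\xi^i,(\tau_0+a^*(\tau_1))\Xi}$, because $\int a_x^*(hT')_x\dd x=-\hat\tau_2-\hat\tau_3$.
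\item The operator $\frac16\int V_NS^*f_NG$ is a constant plus $a(\ell)$, with $\|\ell\|\le C\eps$.
\item The polynomial $\eps^{-1}T'$ is of the form considered in Lemma~\ref{lem:T}. Polarizing~\eqref{eq:T1} in the sources and in the vectors, we see that $\ps{h^{1/2}T\xi^i,h^{1/2}T'\Xi}$ is a constant times $\ps{\xi^i,\Xi}$, plus $O(\eps)$.
\end{itemize}
This proves~\eqref{eq:dress} with $\Xi$ in place of $\xi^j$, and with $\gamma_N$ independent of $i$ and $v$. Choosing $v$ with $\lim\ps{\xi^1,\Xi}\ne0$ shows that $\gamma_N$ is bounded. Both sides of~\eqref{eq:dress} are then uniformly bounded linear functionals of the right-hand vector. By Step~1, $\xi^j$ is asymptotically as close in norm as we wish to a finite linear combination of the $\Xi(v,0)$. So~\eqref{eq:dress} holds.

\medskip\noindent\textbf{Step 4: The equation of motion.}
Let $\widetilde g=g-\eta_2[g]$ and $\mathbf k=(h^{1/2}\widetilde g,G)$. For fixed $s\in\R$ let $W=W(sg)$. Then
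\begin{equation}\label{eq:cov}
W^*\bB W\xi^j=(\bB+s\mathbf k)\xi^j+o(1).
\end{equation}
Indeed, the remaining kinetic terms come from contracting $\eta_3$ or $\eta_4$ with $g$. By~\eqref{eq:k3} their squared norm is at most $C\ps{\eps(\cN+1)+\eps^2\cN^2}_{\xi^j}$. By~\eqref{eq:V}, the remaining interaction terms have squared norm at most $C\ps{\eps^3\cN\cK+\eps^2(\cN+1)}_{\xi^j}$. Both bounds tend to zero.

Since $\cN\le N^{2/5}$ on $\xi^j$, we have $\|(\cN+1)^k(\cK+1)^{1/2}W\xi^j\|\le C_kN^{1+2k/5}$ for all $k$. The part of $W\xi^j$ with $\cN>N^{9/20}$ is therefore negligible in all our norms, and the rest is tame. We apply~\eqref{eq:EL} to the pairs $(\xi^i,W\xi^j)$ and $(\xi^j,W^*\xi^i)$, truncated in this way. With~\eqref{eq:form} and~\eqref{eq:cov} we get
\[
(\lambda_i-\lambda_j)\ps{\xi^i,W\xi^j}=s\ps{\bB\xi^i,\mathbf kW\xi^j}+s\ps{\mathbf kW^*\xi^i,\bB\xi^j}+\ps{\xi^i,[\mathcal Q,W]\xi^j}+o(1).
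\]
Each term can be expanded to first order in $s$ with a remainder $O(s^2)$ that is uniform in $N$. Dividing by $s$, and letting $N\to\infty$ before $s\to0$, we obtain
\begin{multline}\label{eq:Heis}
(\lambda_i-\lambda_j)\ps{\xi^i,(a^*(g)-a(g))\xi^j}=\ps{\bB\xi^i,\mathbf k\xi^j}+\ps{\mathbf k\xi^i,\bB\xi^j}\\
+\big\langle\xi^i,\big(2\Re\ps{\ell_N,g}-\Phi(\mathsf mg+\mu g)\big)\xi^j\big\rangle+o(1).
\end{multline}

The equation $\cK\eta_2=-\sigma_2$ gives $h(\eta_2[g])+\eta_2[hg]=-\sigma_2[g]$, and $\sigma_2[g]\to b|u|^2u^2\overline g$ in $L^2$. Also $\mathsf mg=\eta_2[h(\eta_2[g])]$. So $h\widetilde g$ is bounded in $L^2$, and
\[
h\widetilde g-\eta_2[h\widetilde g]=hg+\sigma_2[g]+\mathsf mg .
\]
By~\eqref{eq:k3}, the kinetic part of $\ps{\bB\xi^i,\mathbf k\xi^j}$ is $\ps{\xi^i,(a^*(h\widetilde g)-a(\eta_2[h\widetilde g]))\xi^j}+o(1)$. The interaction part is given by~\eqref{eq:dress}. Inserting both in~\eqref{eq:Heis}, the terms with $\mathsf m$ cancel. By~\eqref{eq:iso} we arrive at
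\begin{equation}\label{eq:motion}
(\lambda_i-\lambda_j)\ps{\zeta_i,(a^*(g)-a(g))\zeta_j}=\ps{\zeta_i,(\Phi(Lg)+c(g))\zeta_j},
\end{equation}
with $c(g)\in\R$ independent of $i,j$.

\medskip\noindent\textbf{Step 5: Conclusion.}
With $g_n,g_n'$ from~\eqref{eq:BdG}, put $\mathsf b_n=\Phi(ig_n)-i\Phi(ig_n')+z_n$, where $z_n\in\C$. By orthogonality of the basis,
\[
[\mathsf b_n,\mathsf b_l]=0,\qquad[\mathsf b_n,\mathsf b_l^*]=4\beta_n^{-1}\Re\ps{g_n,Lg_n}\,\delta_{nl}
\]
as forms on $D(\cN^{1/2})$. We normalize the pairs so that the last constant is one. Since $\Phi(ig)=i(a^*(g)-a(g))$, equation~\eqref{eq:motion} shows that, for a suitable $z_n$,
\[
(\lambda_i-\lambda_j+\beta_n)\ps{\zeta_i,\mathsf b_n\zeta_j}=0\qquad\text{for all }i,j .
\]
Let $\mathcal V_\lambda$ be the span of the $\zeta_j$ with $\lambda_j=\lambda$, which is finite-dimensional. Then $\mathsf b_n\mathcal V_\lambda\subset\mathcal V_{\lambda-\beta_n}$ and $\mathsf b_n^*\mathcal V_\lambda\subset\mathcal V_{\lambda+\beta_n}$. As $\lambda_1=0$ is the smallest value, $\mathsf b_n\zeta_1=0$ for all $n$. Hence the vectors
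\[
\prod_n\frac{(\mathsf b_n^*)^{m_n}}{\sqrt{m_n!}}\,\zeta_1\in\mathcal V_{\sum_nm_n\beta_n}
\]
are orthonormal. Their span is invariant under $\Phi(ig)$ for $g$ in the real span of the $g_n,g_n'$, and it consists of analytic vectors for these fields. Its closure is therefore invariant under the corresponding Weyl operators and, by density, under all Weyl operators of $q\gH$. By irreducibility it equals $\cF_+$. Thus the $\lambda_j$ are exactly the sums $\sum_nm_n\beta_n$, with multiplicity. This proves Theorem~\ref{thm:spec}\,(ii).\qed

\end{document}
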